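\documentclass[11pt]{article}
\usepackage{times,amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dicut}{dicut}

\begin{document}
\title{Certified sorting with arbitrary errors,\\ and the complexity of noisy sorting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We are given the outcomes of all pairwise comparisons among $n$ items, with no assumption on how they were produced. Call a ranking \emph{$\eps$-certified} if no other ranking saves more than $\eps$ upsets per pair on which the two rankings disagree. We show that such a ranking can be found, on every input, in time $n^{1+o(1)}2^{\poly(1/\eps)}$. This one worst-case guarantee yields both the approximation scheme for feedback arc set in tournaments and the exact noisy sorting theorem of Braverman and Mossel. It also solves all $(1+\eps)$-stable instances exactly, and it extends exact noisy sorting to an adversary who corrects any errors and reverses $O(\log n)$ comparisons of every item.

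We then determine how weak the comparisons may be. If each is independently correct with probability at least $1/2+\ga$, an optimal ranking can be found in time $n^{1+o(1)}2^{\poly(1/\ga)}$. Although the input is random, the problem is NP-hard for $\ga=n^{-\Omega(1)}$. Under the randomized Exponential Time Hypothesis, the limit of polynomial time lies at $\ga=(\log n)^{-\Theta(1)}$.
\end{abstract}

\section{Introduction}
Ranking the teams of a league so that as few games as possible are upsets is NP-hard. There are two well known ways around this.

One is to approximate. Kenyon-Mathieu and Schudy~\cite{KS} come within a factor $1+\eps$ of the fewest upsets on every input. But when a constant fraction of the games are upsets, this guarantee allows a typical team to be misplaced by a linear number of positions. The other is to assume that the outcomes are a true order corrupted by random noise. Braverman and Mossel~\cite{BM} then find an exact optimum, and it places every team within $O(\log n)$ of its true position. Their theorem does not cover a league in which some games are fixed. Its running time is polynomial only if the better team's advantage is bounded away from zero.

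We prove a worst-case theorem from which both results follow. We then use it, together with a hardness result, to find out how far exact noisy sorting can go.

\subsection{The Sorting Models}
An \emph{instance} consists of $n$ items and numbers $q(u,v)=-q(v,u)\in[-1,1]$. In a tournament, $q(u,v)=1$ if $u$ beats $v$. A \emph{ranking} is a bijection $\si$ from the items to $[n]$, and its number of \emph{upsets} is
\[
C(\si)=\sum_{\si(u)<\si(v)}\frac{1+q(u,v)}2 .
\]
A ranking is \emph{optimal} if it minimizes $C$. This is the weighted feedback arc set problem for tournaments, which includes Kemeny rank aggregation. Reading an entry of $q$ and performing an arithmetic operation take unit time. Let $K(\si,\tau)$ be the number of pairs that $\si$ and $\tau$ order differently.

\begin{definition}
A ranking $\si$ is \emph{$\eps$-certified} if
\[
C(\si)\le C(\tau)+\eps K(\si,\tau)\qquad\text{for every ranking }\tau .
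\]
\end{definition}

The permitted error shrinks as $\tau$ approaches $\si$, so the condition constrains $\si$ at every scale. Optimal rankings are $\eps$-certified for all $\eps\ge0$.

\begin{definition}\label{def:noise}
In \emph{noisy sorting with advantage $\ga$} there is an unknown true ranking $\pi$. The outcomes $q(u,v)\in\{\pm1\}$ of different pairs are independent, and each agrees with $\pi$ with probability at least $1/2+\ga$. A \emph{$b$-adversary} sees $\pi$ and all the outcomes. It corrects any set of wrong outcomes, and then reverses any set of outcomes that contains at most $b$ comparisons of each item.
\end{definition}

Finding an optimal ranking when there is no adversary is the problem of \emph{noisy sorting without resampling} (NSWR) from~\cite{BM}.

\subsection{Related Models and Results}
Minimizing $C$ is NP-hard~\cite{ACN,Alon}. An additive error of $\eps n^2$ is achievable in polynomial time~\cite{AFK,FK}, and so is a factor $1+\eps$~\cite{KS}. The latter scheme has been made query efficient~\cite{Ailon,AK} and adapted to streams~\cite{BJW}. Ailon, Begleiter and Ezra~\cite{ABE} estimate $C(\tau)-C(\si)$ to within $\eps K(\si,\tau)$ from few queries, but do not minimize the estimate efficiently. Exact algorithms take time $2^{O(\sqrt{\min C})}\poly(n)$~\cite{Feige,KaS}, a bound that is exponential when the noise is constant.

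Braverman and Mossel~\cite{BM} solve NSWR in time $n^{O(\ga^{-4})}$ with $O_\ga(n\log n)$ queries. In~\cite{BM2} they ask whether algorithms for the noisy problem apply to the worst-case problem and conversely. They note that neither their algorithm nor that of~\cite{KS} does both jobs. Geissmann, Leucci, Liu and Penna show that total dislocation $O(n)$ and maximum dislocation $O(\log n)$ are best possible~\cite{GLLP1}. They attain these bounds in time $O(n\log n)$ when the error probability is below a fixed constant~\cite{GLLP2}. Mao, Weed and Rigollet~\cite{MWR} study estimation of $\pi$ when $\ga$ tends to zero. For an adversary who corrects errors, and on general graphs, Makarychev, Makarychev and Vijayaraghavan~\cite{MMV} obtain cost $(1+\delta)\min C+n\polylog n$.

Bilu and Linial~\cite{BL} introduced stable instances. An instance is \emph{$\rho$-stable} if it has a unique optimum, which stays the unique optimum when each weight is multiplied by its own factor in $[1,\rho]$. Certified algorithms were introduced by Makarychev and Makarychev~\cite{MM}, and our definition is theirs specialized to rankings. We know of no earlier algorithm for $(1+\eps)$-stable tournaments.

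NP-hardness is known to survive random perturbation for several problems~\cite{BRS}, including Kemeny ranking~\cite{XZ}. There the instance being perturbed is itself hard. In NSWR it is a linear order.

\subsection{Main Results}
Throughout, $\beta>0$ is an arbitrary constant. The $o(1)$ terms depend only on $n$ and $\beta$, and all other parameters may vary with $n$.

\begin{theorem}\label{thm:cert}
There is a randomized algorithm that, given any instance and any $0<\eps\le1/2$, runs in time $n^{1+o(1)}2^{\poly(1/\eps)}$ and outputs an $\eps$-certified ranking with probability at least $1-n^{-\beta}$.
\end{theorem}

For fixed $\eps$ the algorithm reads only $n^{1+o(1)}$ of the $\binom n2$ outcomes.

Give the arc from $u$ to $v$ weight $(1+q(u,v))/2$. On the pairs where $\si$ and $\tau$ differ, let $x$ be the weight against $\si$ and $y$ the weight in its favor. Then $C(\si)-C(\tau)=x-y$ and $K(\si,\tau)=x+y$. So $\si$ is $\eps$-certified exactly when it becomes optimal after the arcs in its favor are multiplied by $\frac{1+\eps}{1-\eps}$. In particular $C(\si)\le\frac{1+\eps}{1-\eps}\min C$, which recovers the theorem of~\cite{KS}. Using $\eps/3$ in place of $\eps$ also gives the following.

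\begin{cor}
For $0<\eps\le1$, every $(1+\eps)$-stable instance can be solved exactly, with probability $1-n^{-\beta}$, in time $n^{1+o(1)}2^{\poly(1/\eps)}$.
\end{cor}

Noisy instances are not stable, since they typically have many optima. A much weaker deterministic property is enough for exact solution.

\begin{definition}
Let $0<\eps\le1/2$ and $1\le k\le\ell$. An instance is \emph{$(\eps,k,\ell)$-rigid around $\pi$} if
\[
C(\tau)\ge C(\pi)+2\eps K(\pi,\tau)-kh-\ell
\]
whenever $\tau$ arises from $\pi$ by rearranging $h$ consecutive items, or by moving one item to any position (in which case $h=1$).
\end{definition}

\begin{theorem}\label{thm:rigid}
If an instance is $(\eps,k,\ell)$-rigid around $\pi$, then every $\eps$-certified ranking $\si$ satisfies
\[
\sum_v|\si(v)-\pi(v)|\le \frac{2(kn+\ell)}{\eps},\qquad \max_v|\si(v)-\pi(v)|=O(\ell/\eps^4).
\]
Given $\eps,k,\ell$, but not $\pi$, an optimal ranking can be found with probability $1-n^{-\beta}$ in time
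\[
n^{1+o(1)}2^{\poly(1/\eps)}+n\,2^{O(\sqrt{k\ell}/\eps^3)} .
\]
\end{theorem}

\begin{theorem}\label{thm:noisy}
Consider noisy sorting with advantage $\ga$ and a $b$-adversary. With probability $1-O(n^{-\beta})$, every $\ga/2$-certified ranking $\si$ satisfies
\[
\sum_v|\si(v)-\pi(v)|\le\poly(1/\ga)(1+b)n,\qquad \max_v|\si(v)-\pi(v)|\le\poly(1/\ga)(b+\log n),
\]
and an optimal ranking is found in time $n^{1+o(1)}2^{\poly(1/\ga)\sqrt{(1+b)(b+\log n)}}$. For $b=0$ the time is $n^{1+o(1)}2^{\poly(1/\ga)}$.
\end{theorem}

For fixed $\ga$ the time is almost linear when $b=o(\log n)$ and polynomial when $b=O(\log n)$. The dependence of the dislocation on $b$ is optimal, since the adversary can overwrite all outcomes inside blocks of $b+1$ consecutive items.

Theorem~\ref{thm:noisy} solves NSWR in almost linear time for all $\ga\ge(\log n)^{-c}$, where $c>0$ is an absolute constant. Our last result shows that only the value of $c$ can be improved.

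\begin{theorem}\label{thm:hard}
There is an absolute constant $c'$ for which the following holds. Suppose that a randomized polynomial time algorithm solves NSWR with advantage $\ga(n)$ with probability at least $2/3$, for all probabilities allowed by Definition~\ref{def:noise}.
\begin{enumerate}
\item If $\ga(n)\le n^{-a}$ for some constant $a>0$, then $\mathrm{NP}\subseteq\mathrm{BPP}$.
\item If $\ga(n)\le(\log n)^{-c'}$, then 3SAT on $s$ variables can be solved in randomized time $2^{O(\sqrt s)}$, contrary to the randomized Exponential Time Hypothesis.
\end{enumerate}
\end{theorem}

Our constants $c$ and $c'$ do not match. The reduction uses different error probabilities for different pairs, as the model of~\cite{BM} permits. We leave open whether the problem is hard when they are all equal.

\subsection{Techniques}
We use the two operations of~\cite{KS}: moving one item, and re-sorting an interval up to a small additive error. The main structural fact is Lemma~\ref{lem:local}. It says that any ranking that violates the certificate, however near or far, exposes a profitable operation of one of these kinds. Its proof cuts the line at points that few items cross.

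Many operations can be found and performed at once in nearly linear time, but small improvements might go on for many rounds. We therefore charge a price for each reversed pair, and raise the price in stages. Each stage ends at a random time and shrinks the expected violation by a large factor.

For rigid instances we bound the number of errors in an interval in terms of the number of items that cross its ends. This forces both a certified ranking and the optimum to be close to $\pi$ everywhere. Dynamic programming then finishes the job, as in~\cite{BM}.

In the hardness proof every comparison favors the true order on average, so all incentive to leave that order must come from fluctuations. Items that toss fair coins against a long chain gain by spreading along it. Many such items together exert a predictable pressure, which we use to build Boolean variables.

\subsection{Distances between rankings}
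For any two rankings,
\begin{equation}\label{eq:diff}
C(\si)-C(\tau)=\sum_{\si(u)<\si(v),\ \tau(u)>\tau(v)}q(u,v).
\end{equation}
We often name the items $1,\dots,n$ according to some reference ranking. Then $\Inv(\tau)$ is the set of pairs inverted by $\tau$, and $K(\tau)=|\Inv(\tau)|$. All intervals are intervals of integers.

An item $v$ \emph{crosses} $p$ under $\tau$ if exactly one of $v$ and $\tau(v)$ is at most $p$. Equally many items cross $p$ in each direction, and we call this number $c_\tau(p)$. It is zero for $p\le0$ and $p\ge n$. Moreover,
\begin{equation}\label{eq:cross}
|c_\tau(p)-c_\tau(p-1)|\le1,\qquad \sum_pc_\tau(p)=\frac12\sum_v|\tau(v)-v|\le K(\tau),
\end{equation}
where the last inequality is due to Diaconis and Graham~\cite{DG}.

\section{Finishing a nearly sorted list}
The \emph{area} of a set $S$ of items with respect to $\si$ is the number of pairs $u\in S$, $v\notin S$ with $\si(u)>\si(v)$. The next lemma refines the dynamic program of~\cite{BM}. Counting such sets by integer partitions is an idea of Fomin and Pilipczuk~\cite{FP}.

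\begin{lemma}\label{lem:dp}
Suppose we are given $\si$ and an integer $a\ge1$, and that for some optimal $\tau$ every prefix $\tau^{-1}([p])$ has area at most $a$ with respect to $\si$. Then an optimal ranking can be found in time $n\,2^{O(\sqrt a)}$.
\end{lemma}

\begin{proof}
Take $\si$ to be the identity. The set $\{s_1<\dots<s_p\}$ has area $\sum_j(s_j-j)$, and the sequence $s_j-j$ is nonnegative and nondecreasing. So a set of size $p$ and area at most $a$ is determined by a partition of an integer that is at most $a$. There are $2^{O(\sqrt a)}$ such partitions. Each such set agrees with $[p]$ outside $(p-a,p+a]$.

Form a layered graph on these sets, with an edge from $S$ to $S\cup\{u\}$ of weight $\sum_{v<u,\,v\notin S}q(v,u)$. The edges leaving a set can be computed in time $\poly(a)$. Paths from $\emptyset$ to $[n]$ correspond to the rankings $\tau$ whose prefixes all have area at most $a$. By~\eqref{eq:diff}, the weight of the path is $C(\si)-C(\tau)$. We output a heaviest path.
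\end{proof}

\section{The discrepancy between the true order and certified rankings}\label{sec:dist}
In this section $\pi$ is the identity. For a set $X$ of pairs, let $\xi(X)$ be the sum of $q(v,u)$ over the pairs $u<v$ in $X$. Then $C(\tau)-C(\pi)=\xi(\Inv(\tau))$. In the first two subsections the instance is $(\eps,k,\ell)$-rigid around $\pi$, the ranking $\si$ is $\eps$-certified, and $c=c_\si$.

\subsection{Average proximity}
Rigidity with $h=n$ and the certificate give $2\eps K(\si)-kn-\ell\le C(\si)-C(\pi)\le\eps K(\si)$. Hence
\begin{equation}\label{eq:avg}
\sum_v|\si(v)-v|\le 2K(\si)\le2(kn+\ell)/\eps .
\end{equation}
We need a local form of this bound. For an interval $I$, let $Z(I)$ be the set of inversions of $\si$ with at least one item in $I$.

\begin{lemma}\label{lem:avg}
Let $D\ge1$ be an integer with $|\si(v)-v|\le D$ for all $v$, and let $\Lambda=\lceil128D/\eps\rceil$. Then every interval $I$ with $|I|\le\Lambda$ satisfies $|Z(I)|\le(6k\Lambda+2\ell)/\eps$.
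\end{lemma}

\begin{proof}
We first show that every interval $I=(p,r]\subseteq[n]$ satisfies
\begin{equation}\label{eq:boundary}
\eps|Z(I)|\le k|I|+\ell+16D\,(c(p)+c(r)).
\end{equation}
Let $X$ be the set of inversions of $\si$ inside $\si^{-1}(I)$. These items are consecutive in $\si$, and putting them in the true order reverses exactly the pairs in $X$. The certificate gives $\xi(X)\le\eps|X|$.

Next rearrange the interval $I$ of the true order by sorting on keys. The key of $v$ is $\si(v)$ if $\si(v)\in I$, and $v+1/2$ otherwise. Let $X'$ be the resulting set of inversions. Rigidity gives $\xi(X')\ge2\eps|X'|-k|I|-\ell$.

Consider a pair in which neither item crosses $p$ or $r$. It belongs to each of $X$, $X'$ and $Z(I)$ exactly when it lies in $I$ and is inverted by $\si$. Also, the two items of any pair in these sets are at distance at most $2D$. So the three sets agree outside a set of at most $y=8D(c(p)+c(r))$ pairs. As $\eps\le1/2$,
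\[
\eps|X'|\le\big(\xi(X')-\eps|X'|\big)+k|I|+\ell\le\big(\xi(X)-\eps|X|\big)+\tfrac32y+k|I|+\ell\le \tfrac32y+k|I|+\ell .
\]
Together with $\eps|Z(I)|\le\eps|X'|+y/2$, this proves~\eqref{eq:boundary}.

Let $M$ be the maximum of $|Z(I)|$ over intervals with $|I|\le\Lambda$. Take any $\Lambda$ consecutive integers. The items that cross one of them to the right lie in an interval of length $2\Lambda$. Such an item $v$ crosses $\si(v)-v$ integers in all, and is the smaller item of at least that many inversions. So the values of $c$ at these $\Lambda$ integers sum to at most $2M$.

We can therefore extend an interval attaining $M$, by less than $\Lambda$ on each side, to an interval $(p,r]\subseteq[n]$ with $c(p),c(r)\le2M/\Lambda$. Now~\eqref{eq:boundary} gives
\[
\eps M\le3k\Lambda+\ell+64DM/\Lambda\le3k\Lambda+\ell+\eps M/2. \qedhere
\]
\end{proof}

\subsection{Pointwise proximity}

\begin{lemma}\label{lem:point}
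There is an integer $D_0=O(\ell/\eps^4)$, depending only on $\ell$ and $\eps$, such that $|\si(v)-v|\le D_0$ for all $v$.
\end{lemma}

\begin{proof}
Let $D\ge1$ be the largest dislocation. By symmetry we may assume that $\si(v)=v+D$ for some $v$. Let $M=O(kD/\eps^2+\ell/\eps)$ be the bound of Lemma~\ref{lem:avg}. The items that cross $p$ to the right lie in $(p-D,p]$, and each is inverted with every item that crosses $p$ to the left. Hence $c(p)\le\sqrt M$ for all $p$.

Put $I=[v,v+D]$. Moving $v$ in $\si$ back to position $v$ takes it past the other items of $\si^{-1}(I)$. Moving $v$ in $\pi$ to position $v+D$ takes it past the other items of $I$. The certificate and rigidity give, respectively,
\[
\sum_{u\in\si^{-1}(I)\setminus\{v\}}q(u,v)\le\eps D,\qquad \sum_{u\in I\setminus\{v\}}q(u,v)\ge2\eps D-k-\ell .
\]
The two index sets differ in at most $2(c(v-1)+c(v+D))\le4\sqrt M$ items. So $\eps D\le2\ell+4\sqrt M$. Since $1\le k\le\ell$, it follows that $D=O(\ell/\eps^4)$.
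\end{proof}

\begin{cor}\label{cor:area}
Every prefix of an optimal ranking $\tau$ has area $O(k\ell/\eps^6)$ with respect to $\si$.
\end{cor}

\begin{proof}
Both rankings are $\eps$-certified, so Lemma~\ref{lem:point} applies to both. Suppose that $\tau(u)\le p<\tau(v)$ and $\si(u)>\si(v)$. Then $u\le p+D_0$ and $u>v-2D_0>p-3D_0$. The pair is an inversion of $\si$ or of $\tau$, and $u$ lies in a fixed interval of length $4D_0$. Apply Lemma~\ref{lem:avg} to each ranking with $D=D_0$.
\end{proof}

\subsection{Noisy instances are rigid}

\begin{lemma}\label{lem:noise}
With probability $1-O(n^{-\beta})$, every instance that a $b$-adversary can produce is $(\ga/2,k,\ell)$-rigid around the true order, where
\[
k=\ga^{-1}\ln(8/\ga^2)+2b,\qquad \ell=k+(\beta+2)\ga^{-1}\ln n .
\]
\end{lemma}

\begin{proof}
Consider the outcomes before the adversary acts. A fixed set $X$ of $t\ge1$ pairs has $\E\,\xi(X)\ge2\ga t$. By Hoeffding's inequality, for $y\ge0$,
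\[
\Pr[\xi(X)<\ga t-y]\le e^{-(\ga t+y)^2/2t}\le x^te^{-\ga y},\qquad\text{where } x=e^{-\ga^2/2}\le1-\ga^2/4 .
\]
The sum of $x^{K(\tau)}$ over the rearrangements of $h$ consecutive items is $\prod_{j\le h}\frac{1-x^j}{1-x}\le(4/\ga^2)^h$. Its sum over the moves of a given item is at most $8/\ga^2$. Take $y=\ga^{-1}\big(h\ln(8/\ga^2)+(\beta+2)\ln n\big)$ and apply a union bound over the $O(n^2)$ intervals and items. With the stated probability, $\xi(\Inv(\tau))\ge\ga K(\tau)-y$ for every $\tau$ in the definition of rigidity.

Corrections only increase $\xi$. The reversals decrease $\xi(\Inv(\tau))$ by at most $2bh$.
\end{proof}

\section{The algorithm}\label{sec:alg}
We now make no assumption on the input. Name the items by their current positions, and suppose that reversing the pair $\{u,v\}$ earns $g_{uv}=g_{vu}\in[-1,1]$. The \emph{gain} $G(\tau)$ is the sum of $g$ over $\Inv(\tau)$.

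Moving $u$ to position $z$ takes it past the set $B(u,z)$, which is $(u,z]$ if $z\ge u$ and $[z,u)$ otherwise. This move gains $m(u,z)=\sum_{v\in B(u,z)}g_{uv}$. For an interval $I$, let $\opt(I)\ge0$ be the largest gain of a rearrangement of $I$.

\subsection{Two kinds of moves suffice}
Fix $0<\eta\le1$ and set
\[
\alpha=10^{-6}\eta^3,\qquad \Gamma_u=\max_z\Big(m(u,z)-\frac\eta4|z-u|\Big)\ge0 .
\]

\begin{lemma}\label{lem:local}
For every permutation $\tau$ there is a family $\mathcal I$ of disjoint intervals, each satisfying $\opt(I)\ge\alpha|I|^2$, such that
\[
G(\tau)-\eta K(\tau)\le\sum_u\Gamma_u+\sum_{I\in\mathcal I}|I|^2 .
\]
\end{lemma}

\begin{proof}
Let $c=c_\tau$, let $A=\sum_pc(p)\le K(\tau)$, and let $\lambda=(\eta/192)^2$.

\emph{Cutting the line.} Put $p_0=0$. While $p_{i-1}<n$, let $p_i$ be the least $p>p_{i-1}$ with $c(p)\le\lambda(p-p_{i-1})$. Since $c(n)=0$, the intervals $I_i=(p_{i-1},p_i]$ partition $[n]$. Write $W_i=|I_i|$ and $A_i=\sum_{p\in I_i}c(p)$. By the minimality of $p_i$,
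\begin{equation}\label{eq:mass}
A_i\ge\lambda W_i(W_i-1)/2\ge\lambda W_i^2/4\qquad\text{if }W_i\ge2 .
\end{equation}
If $W_i=1$ then $c(p_i)=0$. In either case $c(p_i)^2\le4\lambda A_i$.

Let $h_i$ be the maximum of $c$ on $[p_{i-1},p_i]$. By~\eqref{eq:cross}, on $I_i$ the function $c$ takes every value between $c(p_i)$ and its maximum on $I_i$. Therefore $h_i^2\le c(p_{i-1})^2+c(p_i)^2+2A_i$, and $\sum_ih_i^2\le4A$.

Call an item $u$ \emph{long} if $u$ and $\tau(u)$ lie in different intervals, and \emph{short} otherwise. Let $n_i$ be the number of long items in $I_i$. It equals the number of long items mapped into $I_i$, and it is at most $c(p_{i-1})+c(p_i)$. So $\sum_in_i^2\le16\lambda A$. By Cauchy--Schwarz,
\[
Y:=\sum_in_ih_i\le8\sqrt\lambda\,A=\eta A/24 .
\]

\emph{Inversions with a long item.} Let $u$ be long, with $z=\tau(u)\in I_i$, and let $N(u)$ be the set of items inverted with $u$. An item in the symmetric difference of $N(u)$ and $B(u,z)$ crosses $z$ if $z>u$, and crosses $z-1$ if $z<u$. There are at most $2h_i$ such items. Over all long $u$, these symmetric differences have total size at most $2Y$.

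A long item $v\in I_i$ belongs to $B(u,\tau(u))$ for at most $c(v-1)+c(v)\le2h_i$ items $u$. So at most $2Y+2Y$ ordered pairs of long items are inverted, which is at most $2Y$ unordered pairs. These are the pairs that are counted twice when we sum over the sets $N(u)$. The inversions with a long item therefore gain at most
\[
\sum_{u\text{ long}}m(u,\tau(u))+4Y\le\sum_u\Gamma_u+\eta A/2+4Y,
\]
where we used $\sum_u|\tau(u)-u|=2A$.

\emph{Inversions of two short items.} Each of these lies inside some $I_i$. Rearrange $I_i$ by sorting on the key $\tau(v)$ for short $v$ and $v+1/2$ for long $v$. This inverts the same pairs of short items as $\tau$ does. Any other inversion consists of a long item $u$ and a short item that crosses $u$, so there are at most $2n_ih_i$ others. The inversions of two short items therefore gain at most $\sum_i\opt(I_i)+2Y$.

Let $\mathcal I$ consist of the $I_i$ with $\opt(I_i)\ge\alpha W_i^2$. For these we use $\opt(I_i)\le W_i^2$. Singletons have $\opt(I_i)=0$, so by~\eqref{eq:mass} the remaining intervals contribute at most $4\alpha A/\lambda\le\eta A/4$. The error terms add up to $\eta A/2+6Y+\eta A/4\le\eta K(\tau)$.
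\end{proof}

\subsection{One round of improvement}
We need the known additive approximation for an interval~\cite{AFK,FK} in a form that runs in linear time. We include a proof, which follows the sampling method of Goldreich, Goldwasser and Ron~\cite{GGR}.

\begin{lemma}\label{lem:additive}
Let $I$ be an interval of $s$ items and let $0<\zeta,\delta<1/2$. In time $s\,2^{\poly(1/\zeta)}\polylog(1/\delta)$ one can find, with probability $1-\delta$, a rearrangement of $I$ of gain at least $\opt(I)-\zeta s^2$, and an estimate of its gain with error at most $\zeta s^2$.
\end{lemma}

\begin{proof}
Let $r=\lceil14/\zeta\rceil$. A labeling $x:I\to[r]$ defines a rearrangement by stable sorting, whose gain is $\sum_{u<v}g_{uv}\mathbf 1[x(u)>x(v)]$. A partition of $I$ into $r$ parts of size at most $\lceil s/r\rceil$ has at most $s^2/2r$ pairs inside parts. Cutting an optimal rearrangement into such parts gives a labeling $x^0$ of gain at least $\opt(I)-s^2/2r$.

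Fix any such partition $V_1,\dots,V_r$. For each $j$ draw a sample of $r^4$ independent uniform items of $I$. Try all ways of guessing labels for the $r$ samples. For each guess, give every $u\in V_j$ the label that maximizes its gain against the $j$th sample. This produces $2^{\poly(r)}$ candidates.

Define $x^j$ from $x^{j-1}$ by relabeling $V_j$ according to this rule, with the labels of the $j$th sample taken from $x^{j-1}$. Then $x^r$ is a candidate, and $x^{j-1}$ is independent of the $j$th sample. For each $u\in V_j$ and each label, the rescaled sample is an unbiased estimate of the gain of $u$ against $x^{j-1}$, with standard deviation at most $s/r^2$. The expected largest error over the $r$ labels is at most $s/r$. So relabeling $u$ alone loses at most $2s/r$ in expectation. Relabeling all of $V_j$ at once costs at most $2$ more for each pair inside $V_j$.

Thus $x^r$ falls short of $\opt(I)$ by at most $3.5s^2/r\le\zeta s^2/4$ in expectation. By Markov's inequality it falls short by at most $\zeta s^2/2$ with probability at least $1/2$. Repeat $O(\log(1/\delta))$ times, estimate the gain of every candidate to within $\zeta s^2/4$ by sampling pairs, and return the best.
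\end{proof}

\begin{lemma}\label{lem:round}
Let $\kappa=\alpha/256$ and $0<\delta<1/2$. In time $n\polylog(n/\delta)\,2^{\poly(1/\eta)}$ one can produce a random permutation $\tau'$ with
\[
\E\,G(\tau')\ge\kappa\max_\tau\big(G(\tau)-\eta K(\tau)\big)-\delta n^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the family given by Lemma~\ref{lem:local} for a maximizing $\tau$. We toss a fair coin and run one of two procedures. In each, the estimates and the calls to Lemma~\ref{lem:additive} have total failure probability at most $\delta$. Gains lie in $[-n^2/2,n^2/2]$, so failure costs at most $\delta n^2$ in expectation. We analyze the procedures assuming success.

\emph{Moving single items.} For each $u$, consider the positions $z$ whose distance from $u$ has the form $\lceil(1+\eta/32)^j\rceil$ with $j\ge0$. Estimate $m(u,z)$ by sampling, to within $\eta|z-u|/32$. Let $z_u$ be the farthest position whose estimate is at least $6\eta|z-u|/32$, or $u$ if there is none. Put $e_u=|z_u-u|$. Then $m(u,z_u)\ge\eta e_u/8$.

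Suppose that $\Gamma_u>0$ is attained at distance $e$, so that $\Gamma_u\le e$. Some tested position on the same side has distance in $[(1-\eta/32)e,e]$. Its gain is at least $7\eta e/32$, so it passes the test. Hence $e_u\ge\Gamma_u/2$.

As in~\cite{BJW}, we perform a random fraction of the moves together. Select each $u$ with $e_u>0$ independently with probability $p=\eta/128$. A selected item gets the key $z_u+1/2$ if $z_u>u$, and $z_u-1/2$ if $z_u<u$. Any other item $u$ gets the key $u$. Sort stably by key.

The gain is the sum of $m(u,z_u)$ over the selected items, up to an error of at most $2$ for each selected pair with $|u-v|\le e_u+e_v$. Charging each pair to its item with the longer move shows that at most $4\sum_ue_u$ pairs satisfy this inequality. So the expected gain is at least
\[
\Big(\frac{p\eta}8-8p^2\Big)\sum_ue_u\ge\frac{\eta^2}{4096}\sum_u\Gamma_u\ge2\kappa\sum_u\Gamma_u .
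\]

\emph{Rearranging intervals.} Treat the integers outside $[n]$ as dummy items, whose pairs have gain zero. Let $S$ be the least power of two that is at least $2n$, and choose $y\in[S]$ uniformly. The \emph{blocks} are the intervals $(y+js,y+(j+1)s]$ that meet $[n]$, for integers $j$ and $s=2,4,\dots,S$. Any two are nested or disjoint, and their total length is $O(n\log n)$.

Run Lemma~\ref{lem:additive} on every block with $\zeta=\alpha/64$. Accept a block of length $s$ if its estimate is at least $2\zeta s^2$; its gain is then at least $\zeta s^2$. Perform the rearrangements of the maximal accepted blocks, and discard the dummy items.

Let $I\in\mathcal I$, and let $s$ be the power of two in $[2|I|,4|I|)$. With probability at least $1/2$ over $y$, the interval $I$ lies in a block of length $s$. That block has $\opt\ge\alpha s^2/16=4\zeta s^2$, so it is accepted. The members of $\mathcal I$ are disjoint, so the squared length of a block is at least the sum of the squared lengths of the members it contains. The expected gain is therefore at least $\frac\zeta2\sum_{\mathcal I}|I|^2=2\kappa\sum_{\mathcal I}|I|^2$.

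Average the two bounds and apply Lemma~\ref{lem:local}.
\end{proof}

\subsection{Raising the price}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
For a price $\theta\in[0,1]$ let
\[
\Phi_\theta(\si)=\max_\tau\big(C(\si)-C(\tau)-\theta K(\si,\tau)\big)\in[0,n^2].
\]
A \emph{round at price $\theta$} applies Lemma~\ref{lem:round} to the current ranking $\si$, with $g_{uv}=(q(u,v)-\theta)/2$ for $\si(u)<\si(v)$. By~\eqref{eq:diff}, the new ranking $\si'$ satisfies
\begin{equation}\label{eq:round}
\E\big[C(\si)-C(\si')-\theta K(\si,\si')\big]\ge\kappa\,\Phi_{\theta+2\eta}(\si)-2\delta n^2 .
\end{equation}

Let $Q\ge1$ be an integer, to be chosen below. Set
\[
\eta=\frac\eps{4Q},\qquad \theta_j=2j\eta,\qquad \rho=\max\Big\{2,\Big(\frac{4n^{\beta+2}}\eps\Big)^{1/Q}\Big\},\qquad R=\Big\lceil\frac\rho\kappa\Big\rceil,\qquad \delta=\frac{\kappa\eps}{16n^{\beta+2}} .
\]
The algorithm starts from any ranking. In stage $j=0,\dots,Q-1$, it chooses $r$ uniformly in $\{0,\dots,R-1\}$ and runs $r$ rounds at price $\theta_j$.

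Let $\phi_j$ be the expectation of $\Phi_{\theta_j}$ after $j$ stages. Imagine running stage $j$ for all $R$ rounds, producing $\si_0,\dots,\si_R$. By the triangle inequality for $K$,
\[
\sum_{r<R}\big(C(\si_r)-C(\si_{r+1})-\theta_jK(\si_r,\si_{r+1})\big)\le C(\si_0)-C(\si_R)-\theta_jK(\si_0,\si_R)\le\Phi_{\theta_j}(\si_0).
\]
Taking expectations and using~\eqref{eq:round} gives $R(\kappa\phi_{j+1}-2\delta n^2)\le\phi_j$. Hence $\phi_{j+1}\le\phi_j/\rho+2\delta n^2/\kappa$, and
\[
\phi_Q\le n^2\rho^{-Q}+4\delta n^2/\kappa\le\eps n^{-\beta}/2 .
\]
We have $\theta_Q=\eps/2$, and distinct rankings have $K\ge1$. So a ranking that is not $\eps$-certified has $\Phi_{\theta_Q}>\eps/2$. By Markov's inequality, the output fails to be certified with probability at most $n^{-\beta}$.

There are at most $QR$ rounds. The total time is at most $\rho\,n\polylog(n)\,2^{(4Q/\eps)^a}$ for an absolute constant $a$. Choose $Q=\lceil(\log n)^{1/(4a)}\rceil$. Then $\rho\le n^{o(1)}/\eps$ and
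\[
(4Q/\eps)^a\le(4Q)^{2a}+\eps^{-2a}=O(\sqrt{\log n})+\eps^{-2a}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:rigid} and~\ref{thm:noisy}]
The dislocation bounds of Theorem~\ref{thm:rigid} are~\eqref{eq:avg} and Lemma~\ref{lem:point}. To find an optimum, compute an $\eps$-certified ranking by Theorem~\ref{thm:cert}. Then run Lemma~\ref{lem:dp} with the area bound of Corollary~\ref{cor:area}.

Theorem~\ref{thm:noisy} follows by Lemma~\ref{lem:noise}. For $b=0$, use $x\sqrt{\log n}\le x^3+(\log n)^{3/4}$ with $x=\poly(1/\ga)$.
\end{proof}

The dynamic program never increases $C$. So, run with precision $\min\{\eps,\ga/2\}$, the same algorithm is a $\frac{1+\eps}{1-\eps}$-approximation on every input and is exact on noisy inputs. It does both of the jobs discussed in~\cite{BM2}.

\section{Hardness for weak comparisons}\label{sec:hard}
Let $H$ be a set of arcs $(i,j)$ on $[\nu]$, all with $i<j$. Let $\dicut(H)$ be the largest number of arcs that leave a set of vertices. Computing it is NP-hard~\cite{LKM}.

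Indeed, take a graph on $t$ vertices and orient it acyclically. Attach to each vertex $t-1$ pendant sources, and enough pendant sinks to make its outdegree $t$. If a set $A$ of original vertices spans $e(A)$ edges, the best cut extending $A$ has $t(t-1)+|A|-e(A)$ arcs. The maximum of $|A|-e(A)$ is the independence number.

\subsection{The construction}
We first allow some comparisons to be fair coins. Set
\[
N=4\nu^4,\qquad L=N^{10},\qquad w=\frac L{4\nu},\qquad \lambda=\frac{N^2}4,\qquad \omega=\frac{\lambda w}{2\nu}=\frac{N^{12}}{32\nu^2}.
\]
Let $W$ be a simple random walk from $0$, and put $F(x)=N^7\,\E\max_{0\le y\le x}W(y)$ for $0\le x\le L$. The walk is at its running maximum at time $x$ with probability $2^{-x}\binom x{\lfloor x/2\rfloor}$. For $x\ge1$ this lies between $1/(2\sqrt x)$ and $1/\sqrt x$. The maximum then increases with probability $1/2$. Hence $F(L)=O(N^{12})$, all increments of $F$ are at least $\lambda$, and the increments beyond $L/2$ are at most $3\lambda$.

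Vertex $i$ is given two \emph{wells}, $a_i=L/2+(\nu+1-i)w$ and $b_i=a_i+\nu w$. The wells are spaced $w$ apart, and $a_j<a_i<b_j<b_i$ whenever $i<j$. Define
\[
U_i(x)=\begin{cases}F(x),&x\le a_i,\\ F(a_i)-\lambda\dist(x,\{a_i,b_i\}),&x\ge a_i,\end{cases}\qquad\qquad V_i=F-U_i .
\]
Then $V_i(0)=0$, and the increments of $V_i$ lie in $[0,N^2]$.

The true order begins with groups $P_1,\dots,P_\nu$ of $N^7$ items each. Next come groups $S_1,\dots,S_\nu$ of $N^6$ items each. We call these $m=\nu(N^7+N^6)$ items \emph{movers}. Last come $L$ \emph{posts}, numbered $1,\dots,L$. A comparison is correct with probability $(1+\mu)/2$, where $\mu\in[0,1]$ is as follows.
\begin{center}
\begin{tabular}{l|l}
pair & $\mu$\\ \hline
two posts & $1$\\
an item of $P_i$ and an item of $S_i$ & $1$\\
an item of $S_i$ and post $t$ & $(V_i(t)-V_i(t-1))/N^6$\\
an item of $S_i$ and an item of $S_j$, for $(i,j)\in H$ & $\omega/N^{12}$\\
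any other pair & $0$
\end{tabular}
\end{center}
The items of $P_i$ gain by spreading among the posts, but it is costly for them to pass $S_i$. They push $S_i$ forward against the resistance $V_i$, until it settles in a well.

Let $g_{uv}=1$ if the comparison of $u$ and $v$ is wrong, and $g_{uv}=-1$ otherwise. Then $\E g=-\mu$, and the gain relative to the true order $\pi$ is $G(\tau)=C(\pi)-C(\tau)$. We compare $G$ with the function
\[
\Psi(x)=\sum_iU_i(x_i)-\omega\,\big|\{(i,j)\in H:x_i>x_j\}\big|,\qquad x\in\{0,\dots,L\}^\nu .
\]

\begin{claim}\label{cl:psi}
$\max\Psi=\sum_iF(a_i)-\omega\big(|H|-\dicut(H)\big)$.
\end{claim}

\begin{proof}
We have $U_i(x)\le F(a_i)-\lambda\dist(x,\{a_i,b_i\})$ for all $x$, with equality at the wells. If $x_i$ is at distance at least $w/2$ from both of its wells, move it to one of them. This adds at least $\lambda w/2=\nu\omega$ to $U_i$ and loses at most $\nu\omega$ on arcs. Once each $x_i$ is at distance less than $w/2$ from one of its wells, rounding to the wells preserves their order. So the maximum is attained with every $x_i$ at a well. An arc $(i,j)$ is then penalized unless $x_i=a_i$ and $x_j=b_j$.
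\end{proof}

\subsection{The optimum of the random instance}

\begin{lemma}\label{lem:value}
With probability $1-o(1)$ as $\nu\to\infty$, we have $|\max G-\max\Psi|=O(\nu N^{11}\log N)=o(\omega)$.
\end{lemma}

\begin{proof}
Let $\bar g=g-\E g$. For a mover $u$, let $W_u(x)=\sum_{t\le x}\bar g_{ut}$, where $t$ ranges over posts. For $u\in P_i$ this is a simple random walk. The following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(a)] $|W_u(x)|\le h:=\lceil N^5\log N\rceil$ for all movers $u$ and all $x$.
\item[(b)] $\big|\sum_{u\in P_i}\max_{y\le x}W_u(y)-F(x)\big|\le N^9$ for all $i$ and $x$.
\item[(c)] For every ordering of the movers, the sum of $\bar g$ over its inversions is at most $m^{3/2}\log N$ in absolute value.
\item[(d)] Take any ordering of the movers and any $r$ posts. Assign to each of these posts a sign and an interval of that ordering. Then the signed sum of $\bar g$ over the resulting pairs is at most $(r+m)\sqrt m\log N$.
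\end{enumerate}
For (b), apply the bounded differences inequality to the $N^{17}$ signs involved. The others follow from Hoeffding's inequality and a union bound. In (d) there are at most $rm$ terms, so a given choice fails with probability $e^{-\Omega((r+m)\log^2N)}$. The number of choices is $e^{O((r+m)\log N)}$. In (c) the same two bounds hold with $r=0$.

For a ranking $\tau$ and a mover $u$, let $x_u$ be the number of posts that precede $u$.

\emph{Sorting the posts loses little.} Let $\tau'$ arise from $\tau$ by sorting the posts within the positions they occupy. Let $\rho(t)$ be the rank of post $t$ among the posts in $\tau$, and let $K=K(\rho)$. Then
\[
G(\tau)-G(\tau')=-K+\sum_t\sum_{u\text{ mover}}g_{ut}\big(\mathbf 1[\rho(t)\le x_u]-\mathbf 1[t\le x_u]\big).
\]
Put $\Delta=4\sqrt m\log N$. The posts with $|\rho(t)-t|\le\Delta$ contribute at most $2\Delta+1$ for each mover. By~\eqref{eq:cross}, the number $r$ of other posts is at most $2K/\Delta$. For each post, the movers with a nonzero coefficient form an interval in the ordering of the movers, and these coefficients have one sign. Also $\sum_u|\E g_{ut}|\le\nu N^2\le\sqrt m$. By (d), these $r$ posts contribute at most
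\[
(2r+m)\sqrt m\log N\le K+m^{3/2}\log N .
\]
So $G(\tau)\le G(\tau')+O(m^{3/2}\log N)$. Since $m^{3/2}=O(\nu N^{11})$, we may assume that the posts are sorted.

\emph{Upper bound.} By (a) and (c), up to an error of $O(\nu N^{11}\log N)$ the gain now equals
\begin{equation}\label{eq:gain}
\sum_i\Big(\sum_{u\in P_i}W_u(x_u)-K(P_i,S_i)\Big)-\frac1{N^6}\sum_i\sum_{v\in S_i}V_i(x_v)-\frac\omega{N^{12}}\sum_{(i,j)\in H}K(S_i,S_j),
\end{equation}
where $K(A,B)$ counts the inversions between the groups $A$ and $B$.

Let $y_i$ be the $h$th smallest of the values $x_v$ for $v\in S_i$. An item $u\in P_i$ with $x_u>y_i$ is inverted with at least $h$ items of $S_i$. By (a), its net contribution to the $i$th bracket is at most $0$. So every $u\in P_i$ contributes at most $\max_{y\le y_i}W_u(y)$. By (b) and the monotonicity of $F$, the bracket is at most
\[
F(y_i)+N^9\le\frac1{N^6}\sum_{v\in S_i}F(x_v)+\frac{hF(L)}{N^6}+N^9=\frac1{N^6}\sum_{v\in S_i}F(x_v)+O(N^{11}\log N).
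\]
Choose $v_i\in S_i$ uniformly and independently. If $i<j$ and $x_{v_i}>x_{v_j}$, the pair $\{v_i,v_j\}$ is inverted. So \eqref{eq:gain} is at most $\E\,\Psi(x_{v_1},\dots,x_{v_\nu})+O(\nu N^{11}\log N)$, which gives the upper bound.

\emph{Lower bound.} Let $x$ maximize $\Psi$, and keep the posts sorted. Place $S_i$ after the first $x_i$ posts. Place each $u\in P_i$ after the first $y$ posts, where $y\le x_i$ maximizes $W_u(y)$. Use the true order within each gap between posts. Then $K(P_i,S_i)=0$, and by (b) the quantity~\eqref{eq:gain} is at least $\Psi(x)-\nu N^9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The instance has $n_0=m+L=O(\nu^{40})$ items, and its probabilities can be computed in polynomial time. We sample it and compute $C(\pi)$. An optimal ranking then gives $\max G$. By Claim~\ref{cl:psi} and Lemma~\ref{lem:value}, rounding recovers $\dicut(H)$ with probability $1-o(1)$.

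Take $n\ge n_0$ with $\ga(n)\le n_0^{-3}$. Raise every probability of a correct outcome that is below $1/2+n_0^{-3}$ to that value. This changes the distribution by at most $1/n_0$ in total variation. Append $n-n_0$ items at the top of the true order, all of whose comparisons are correct. This changes neither $C(\pi)$ nor $\min C$. The result is an instance of NSWR with advantage $\ga(n)$. So the assumed algorithm computes $\dicut(H)$ with probability at least $2/3-o(1)$.

In the first case we can take $n=\poly(\nu)$. In the second, a 3SAT formula on $s$ variables reduces in polynomial time to a set $H$ with $n_0^3\le s^A$, for an absolute constant $A$. Take $c'=2A$ and $n=2^{\lceil\sqrt s\rceil}$, with logarithms to base $2$. Then $\ga(n)\le s^{-A}\le n_0^{-3}$, and the running time is $2^{O(\sqrt s)}$.
\end{proof}

\end{document}
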